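# Fields interpretable in mapping class groups and in relatively hyperbolic groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that no infinite field is interpretable in the first-order theory of a mapping class group. We also prove that an infinite field interpretable in a relatively hyperbolic group is interpretable in one of its peripheral subgroups, whatever these subgroups are.

## 1. Introduction

After Sela [Se06] and Kharlampovich–Myasnikov [KM06] solved Tarski's problem, Pillay [Pi08] conjectured that the theory of nonabelian free groups interprets no infinite field. Perin, Pillay, Sklinos and Tent [PPST] extended the conjecture to torsion-free hyperbolic groups and proved that the generic type is foreign to every interpretable field. Byron and Sklinos [BS19] ruled out definable fields in free groups. Sklinos [Sk] then proved Pillay's conjecture, using Sela's quantifier elimination and description of imaginaries. Here we answer the same question for two much larger classes of groups. Interpretations may always use parameters.

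**Theorem 1.** *Let $\Sigma$ be a compact connected oriented surface with finitely many marked points. No infinite field is interpretable in any model of the theory of the mapping class group $\mathrm{Mod}(\Sigma)$.*

This includes the braid groups.

**Theorem 2.** *Let $G$ be hyperbolic relative to subgroups $P_1,\dots,P_m$. Every infinite field interpretable in $G$ is interpretable in some $P_i$. Every infinite field interpretable in a model of $\mathrm{Th}(G)$ has an elementary extension that is interpretable in a model of some $\mathrm{Th}(P_i)$.*

Torsion is allowed, and the $P_i$ need not be finitely generated. Trivial peripheral subgroups give back Sklinos's theorem, for all hyperbolic groups. The theory of $(\mathbb Z,+)$ is one-based, so it interprets no infinite field [Pi96, Chapter 4]. Hence Theorem 2 also excludes infinite fields in limit groups and in lattices of real hyperbolic space. It shows too that every infinite field interpretable in a free product $A*B$ of arbitrary groups is interpretable in $A$ or in $B$.

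Peripheral subgroups can really contribute fields. The Heisenberg group $UT_3(\mathbb Z)$ interprets $\mathbb Q$ and is a centralizer in $UT_3(\mathbb Z)*\mathbb Z$. We do not claim a converse to Theorem 2 when the peripheral subgroups are not definable.

Both theorems come from a result about groups that act acylindrically on a hyperbolic Cayley graph, possibly with an abelian kernel. The precise hypothesis is Definition 3.1. It holds for every torsion-free acylindrically hyperbolic group, and it restricts the finite subgroups when there is torsion.

**Theorem 3.** *Let $\mathcal M$ be an admissible structure and $\mathbb K$ an infinite field interpretable in a nonstandard extension ${}^*\mathcal M$. Then $\mathbb K$ is isomorphic to a field that is interpretable with parameters of finite length and whose elements all have representatives in a ball of finite radius.*

The proofs use neither quantifier elimination nor any description of imaginaries. They do build on several earlier ideas.

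- Permuting independent summands comes from [PPST] and [Sk].
- Shortening through actions on real trees is due to Rips and Sela [RS94].
- The subgroups $\Gamma_\lambda$ and $H$ below are studied by Debruille [De26], who credits them to Ould Houcine. For torsion-free hyperbolic groups she proves that they are elementary with respect to positive formulas. We need this for all formulas.
- Sela [Se10] reduced the theory of a free product to the theories of its factors.
- Section 6.3 is in the spirit of the covering theorems of Newelski and Petrykowski [NP06].
- The reduction of words in Section 6.5 resembles the one used for the curve graph in [DKN].

## 2. Overview

Let $\Gamma$ be a nonstandard extension of a free group and $\lambda$ an infinite integer. Let $\Gamma_\lambda$ and $H$ consist of the elements of length $O(\lambda)$ and $o(\lambda)$ respectively. Suppose that every tuple of $\Gamma_\lambda$ has the same type over $H$ as a tuple half as long. Then a shortest solution of any formula over $H$, if it lies in $\Gamma_\lambda$, lies in $H$. This is the shortening argument, applied to arbitrary formulas instead of equations. The technical part of the paper proves the supposition.

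**Strategy:** The group $\Gamma_\lambda$ acts transitively on a real tree, with point stabilizer $H$. We consider isomorphisms between subgroups with convex orbits that fix $H$ pointwise, and show that they form a back-and-forth system. To extend such a map to a new arc, we build a copy of the arc whose translates overlap exactly as those of the original do. The theory of real trees handles finitely many overlaps at a time, and saturation handles all of them together. Everything of length $o(\lambda)$ stays fixed, so there is no descent to lower scales and no termination to prove.

Now suppose a field has an element whose representatives are all much longer than the parameters. We take the sum and the product of many independent copies of this element. Both are invariant under a large alternating group, and we show that so much symmetry forces the copies to be equal. An invariant measure on the field then lets us shorten the parameters too, which gives Theorem 3. For Theorems 1 and 2 it remains to identify the structure induced on balls.

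**Paper structure:** Section 3 fixes the model-theoretic setting. Section 4 collects the results on real trees. Section 5 constructs the back-and-forth system. Section 6 proves the three theorems.

## 3. Some model theory

### 3.1 Admissible structures

**Definition 3.1.** Let $G$ be a group and $Z$ a normal subgroup. Fix a generating set of $\bar G=G/Z$, possibly infinite, and let $|g|$ be the word length of $gZ$. We call $G$ *admissible* if the following hold.

- **(A1)** $Z$ is torsion-free abelian, $Z/Z^n$ is finite for every $n\ge1$, and the centralizer of $Z$ has finite index in $G$.
- **(A2)** The Cayley graph of $\bar G$ is hyperbolic and $\bar G$ acts on it acylindrically. That is, for each $r$ there are $R,N$ such that at most $N$ elements move each of two given points at distance $\ge R$ by at most $r$.
- **(A3)** For each $r$ there are $R$ and a finite set $\Omega\subset\bar G$ with the following property. Suppose $F\le\bar G$ has order at most $r$, $|x|\ge R$, and all elements of $F\cup x^{-1}Fx$ have length at most $r$. Then $y^{-1}Fy\subset\Omega$ for some $y$ with $|y|\le R$.

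An *admissible structure* is a many-sorted structure $\mathcal M$ with an admissible group $G$ as one sort, in which each basic relation other than the group law involves only elements of $G$ of bounded length. Elements of the other sorts have length $0$. The length of a tuple is the largest length of its entries.

Condition (A3) is automatic if $\bar G$ is torsion-free or the generating set is finite.

### 3.2 Nonstandard extensions

We work in a special elementary extension of a large initial segment of the universe of sets [Ho93, §10.4]. We take it $\kappa$-saturated, with all reducts strongly $\kappa$-homogeneous, where $\kappa$ exceeds the continuum and the sizes of the structures under discussion. Any given model of $\mathrm{Th}(\mathcal M)$ can then be embedded elementarily in ${}^*\mathcal M$. Every nonempty internal set of tuples has a shortest element.

Put $\Gamma={}^*G$. Inside $\Gamma$ we write $Z$ for ${}^*Z$, which still satisfies (A1). Let $\Gamma_{\rm fin}$ be the subgroup of elements of finite length. For an infinite integer $\lambda$ put
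$$\|g\|=\mathrm{st}(|g|/\lambda),\qquad \Gamma_\lambda=\{g:\|g\|<\infty\},\qquad H=\{g:\|g\|=0\}.$$

A subgroup $B\supseteq\Gamma_{\rm fin}$ also denotes the substructure consisting of $B$ and all the other sorts. Maps that fix $H$ are extended to those sorts by the identity, and they then preserve all the additional relations. For an interpretable set $X$, we write $X(B)$ for the set of its elements that have a representative in $B$.

### 3.3 Disjoint unions

**Lemma 3.2.** *An infinite field $\mathbb K$ interpretable in a disjoint union of two structures $\mathcal N_1,\mathcal N_2$ is interpretable in one of them.*

*Proof.* Every definable subset of $N_1^m\times N_2^n$ is a finite union of definable rectangles. Let $F:N_1^m\times N_2^n\to\mathbb K$ be a definable surjection. Call the sets $F(a,N_2^n)$ rows and the sets $F(N_1^m,b)$ columns. Apply the rectangle property to $F(a,b')=F(a',b)$ and to the graphs of the operations. This gives $k$ such that:

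- a row meets a column in at most $k$ points;
- the sum or product of two rows is covered by $k$ rows, and likewise for columns.

Suppose there are an infinite column and an infinite row. Choose $x_1,\dots,x_l$ in the column and $y_1,\dots,y_l$ in the row so that the $l!$ sums $\sum_i x_iy_{\pi(i)}$ are distinct. Each $x_i$ lies in some row, so these sums are covered by $k^{2l}$ rows. Likewise they are covered by $k^{2l}$ columns. Thus $l!\le k^{4l+1}$, which is false for large $l$.

So we may assume that all columns are finite. As $b$ varies, the equivalence relation $F(a,b)=F(a',b)$ takes finitely many forms, each with finitely many classes. Hence finitely many rows cover $\mathbb K$, and the rectangle property gives an interpretation in $\mathcal N_2$. ∎

## 4. Real trees

An *arc* is a nondegenerate compact segment. Two subtrees *overlap* if they share an arc. Stabilizers of arcs are pointwise stabilizers.

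### 4.1 Background

**Fact 4.1** (Imanishi; [GLP, Theorem 3.1]). *Let $I$ be a finite disjoint union of compact intervals. Let $\Phi$ be a finite set of isometries between subintervals, closed under inversion. Then $I$ can be cut into finitely many edges, of two kinds.*

1. *If the domain of $\varphi\in\Phi$ overlaps an edge of the first kind, then $\varphi$ maps the whole edge onto an edge of the first kind. No composition of generators reverses such an edge.*
2. *An edge of the second kind is covered by finitely many images of any of its subintervals under compositions of generators.*

Edges of the second kind are those in minimal components, where orbits are dense, and (2) follows by compactness. At an endpoint, note that the germ has an infinite orbit, since otherwise nearby orbits would be finite. So it is equivalent to a germ at an interior point.

An action is *of surface type* if it is dual to an arational measured lamination on a compact hyperbolic 2-orbifold with only conical singularities. Such an action is *indecomposable*: every arc is covered by finitely many translates of any given arc, with consecutive translates overlapping. Its nontrivial point stabilizers are the boundary and cone subgroups. The orbifold group is freely indecomposable relative to these. A non-elliptic finitely generated subgroup of infinite index splits freely relative to its own point stabilizers. See [Gu08, §1] and [GL17, §5].

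**Fact 4.2** (Rips, Sela; [Gu08, Theorem 5.1]). *Let a finitely generated group act minimally and nontrivially on a real tree, with trivial arc stabilizers. Suppose that it has no free splitting relative to some finite family of elliptic subgroups, and that no subgroup acts on a line with dense orbits. Then there is an invariant family of pairwise non-overlapping subtrees, finitely many of which cover any arc, such that the stabilizer of each acts on it with surface type.*

Mirrors do not occur here. A mirror transverse to the foliation would fix an arc, and a mirror inside a leaf can be absorbed into a point stabilizer.

**Fact 4.3** ([Ho17, Theorem 5.3]). *Let a countable group $G_1*\dots*G_k*F$, with $F$ free of finite rank, act minimally on a real tree $T$ with trivial arc stabilizers and each $G_i$ elliptic. Then there are minimal simplicial metric trees $T_n$ with trivial edge stabilizers, whose nontrivial point stabilizers are the conjugates of the $G_i$, such that their translation length functions converge to that of $T$ and there are equivariant $1$-Lipschitz maps $T_n\to T$.*

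**Fact 4.4** ([LM08], [Ha09]; [EGPS] for non-orientable surfaces). *The closure of the mapping class group orbit of an arational measured lamination is the set of measured laminations without one-sided closed leaves. This set is also the closure of the set of weighted two-sided simple closed curves.*

We apply this to orbifolds by treating cone points as punctures. We write $\mathrm{tl}$ for translation length.

**Lemma 4.5.** *Let $S$ act on $T$ with surface type, let $c>0$, and let $\mathcal G$ have finite index in the mapping class group. There are automorphisms $\alpha_n$ of $S$ induced by $\mathcal G$, and points $p_n\in T$ for each $p\in T$, with the following properties.*

1. *$d(p_n,\alpha_n(s)q_n)\to c\,d(p,sq)$ for all $p,q,s$, and $\alpha_n(\mathrm{Stab}(p))$ fixes $p_n$.*
2. *If $s$ is hyperbolic, then $\mathrm{tl}(\alpha_n(s))\ne c\,\mathrm{tl}(s)$ for large $n$.*
3. *Given $\varepsilon>0$ and points $p,q,u,v$, only finitely many $s$ are such that $\alpha_n(s)[p_n,q_n]$ and $[u_n,v_n]$ share an arc of length $\varepsilon$ for some $n$. Likewise only finitely many $s$ make $s[p,q]$ and $[u,v]$ share such an arc.*

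*Proof.* Let $\mu$ be the lamination. By Fact 4.4 its orbit accumulates at $0$, and hence so does $\mathcal G\mu$. Let $\mu'\in\mathcal G\mu$ be small and $\gamma$ a two-sided curve. Then $i(\mu',\gamma)$ is small and positive. The $k$-th Dehn twist of $\mu'$ about $\gamma$ differs from $k\,i(\mu',\gamma)\gamma$ by an error that tends to $0$ with $\mu'$, uniformly in $k$. Since $\mathcal G$ contains a power of this twist, the closure of $\mathcal G\mu$ contains all weighted two-sided curves, and so all multiples of $\mu$.

Choose $\mu_n\in\mathcal G\mu$ so close to $(c+1/n)\mu$ that (2) holds, where $T$ twisted by $\alpha_n$ is dual to $\mu_n$. Fix a point $x$ of the universal cover. Each $p\in T$ lies between the images of two translates of $x$. Let $p_n$ divide the corresponding segment for $\mu_n$ in the same ratio. If $p$ is fixed by $s\ne1$, use the midpoint between the images of $x$ and $sx$. Since $\mu$ has no atoms, (1) follows.

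The segments in (3) lie in the images of one compact convex set $\Delta$. An overlap of length $\varepsilon$ means that the leaves meeting both $\Delta$ and $s\Delta$ have $\mu_n$-measure at least $\varepsilon$. If this happened for infinitely many $s$, a subsequence of the sets $s\Delta$ would converge to a point at infinity. By weak convergence, the leaves of $\mu$ ending at that point would have positive measure. But there are finitely many such leaves, and $\mu$ has no atoms. ∎

**Fact 4.6** ([Bo08], [DGO, §6], [Os16, Theorem 1.1], [Hu16, Lemmas 5.5 and 5.6]). *Assume (A2).*

1. *Stable translation lengths of loxodromic elements are bounded below. Each loxodromic $u$ lies in a unique maximal virtually cyclic subgroup $E(u)$, whose finite subgroups have uniformly bounded order. Distinct such subgroups have finite intersection. If the quasi-axes of $u$ and $v$ fellow travel for longer than a fixed multiple of $1+\mathrm{tl}(u)+\mathrm{tl}(v)$, then $E(u)=E(v)$.*
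2. *An unbounded subgroup contains a loxodromic element. If it is not virtually cyclic, it normalizes a unique maximal finite subgroup $F$, and it contains arbitrarily many pairwise non-commensurable loxodromic elements $u$ with $E(u)=F\times\langle u\rangle$.*

### 4.2 The limit tree

Fix an admissible $G$ and an infinite $\lambda$. The space $Y=\Gamma_\lambda/H$, with $d(xH,yH)=\|x^{-1}y\|$, is an asymptotic cone of a hyperbolic graph and so a real tree. The group $\Gamma_\lambda$ acts transitively, $H$ is the stabilizer of the base point $o$, and $Z$ acts trivially. "Translate" refers to this action. When we apply saturation to a statement about $Y$, we replace an error $\varepsilon$ by the internal error $\varepsilon\lambda$.

If $u\in H$ is loxodromic, its fixed set in $Y$ is the line through $o$ traced by its nonstandard powers. The translates of these lines are the *axes*. An arc is *linear* if it lies in an axis. We write $C(K)$ for the centralizer of $K$ in $\Gamma_\lambda$.

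**Lemma 4.7.**

1. *Distinct axes do not overlap. An arc is linear if and only if its stabilizer is infinite modulo $Z$. Otherwise the stabilizer has uniformly bounded order modulo $Z$.*
2. *Let $E$ be the setwise stabilizer of an axis through $o$, and $E_0=E\cap H$. Then $E=W\rtimes E_0$, where $W\cong\mathbb R$ centralizes $Z$ and acts on the axis as the full group of translations, and $E_0$ acts on $W$ by $\pm1$. The group $E_0/Z$ has finitely many conjugacy classes of finite subgroups. For $g\notin E$, the group $(E\cap gEg^{-1})/Z$ has bounded order.*
3. *There is a finite $\Omega\subset\bar G$ such that, if $K$ is the stabilizer of a non-linear arc and $p\in\mathrm{Fix}(K)$, then $x^{-1}Kx/Z\subset\Omega$ for some $x$ with $xo=p$. Moreover $ZC(K)$ has finite index in the normalizer of $K$, and $C(K)$ is transitive on $\mathrm{Fix}(K)$.*

*Proof.* By Fact 4.6, overlapping axes come from the same group $E(u)$ and coincide. The setwise stabilizer of the axis of $u$ is the preimage of $E(u)$ in $\Gamma_\lambda$.

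An element fixing an arc shifts the middle part of a geodesic representing the arc along itself, up to a bounded error. If the shift exceeds a suitable standard constant, the element is loxodromic and the arc lies in its axis. So the stabilizer $K$ of a non-linear arc moves all points of the middle part by at most a fixed standard amount. Acylindricity now gives (1). Elements of $K$ have finite order modulo $Z$, so their shift is bounded along every arc of $\mathrm{Fix}(K)$. Then (A3) gives the first assertion of (3).

The elements of the normalizer that act trivially on $Z$ and on $K/Z$ form a subgroup of finite index. This subgroup maps to $H^1(K/Z,Z)$, which is finite by (A1), with kernel inside $ZC(K)$. This proves the index statement, and the same argument applies in $G$.

For transitivity we may assume that $K$ is standard, meaning $K={}^*K_0$ with $K_0\le G$. Given $p$, the conjugate $x^{-1}Kx$ is standard too. By transfer, some element of $xG$ normalizes $K$. By the index statement in $G$, some element of $xGZ$ centralizes $K$. It sends $o$ to $p$.

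For (2), choose $u\in H$ centralizing $Z$ whose image generates a normal subgroup of standard finite index in the group $E(u)$. The internal group generated by $Z$ and $u$ is torsion-free abelian. The divisible part of its intersection with $\Gamma_\lambda$ is a $\mathbb Q$-vector space on which $E$ acts through a finite group. By saturation, signed translation length maps this space onto $\mathbb R$. Maschke's theorem gives an equivariant section, and $W$ is its image.

Finally, $E_0/Z$ is an extension of a finite group by a convex subgroup of ${}^*\mathbb Z$ or by the corresponding dihedral group. The dihedral group has two classes of reflections. This and Fact 4.6 give the remaining assertions. ∎

Call an arc $J$ *generic* if $gJ$ overlaps $J$ only when $g$ fixes $J$. Say that an arc *avoids* a family of arcs if none of its translates overlaps a member of the family.

**Lemma 4.8.** *Let $K$ be the stabilizer of a non-linear arc, $\mathcal J$ a countable family of arcs, and $l>0$. Then $\mathrm{Fix}(K)$ contains a generic arc of length $l$ that has stabilizer $K$ and avoids $\mathcal J$.*

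*Proof.* We may assume $K={}^*K_0$. Let $\bar C$ be the image of $C_G(K_0)$ in $\bar G$. By Lemma 4.7(3), $\bar C$ is unbounded. It is not virtually cyclic, since $\mathrm{Fix}(K)$ would then be an axis. A finite subgroup normalized by $\bar C$ fixes $C(K)o=\mathrm{Fix}(K)$, so the maximal one is $K_0/Z$. Fact 4.6 therefore gives arbitrarily many non-commensurable $u_i\in C_G(K_0)$ with $E(u_i)=(K_0/Z)\times\langle u_i\rangle$. Their axes lie in distinct orbits.

Fix $m$. Only finitely many orbits of axes meet one of the first $m$ members of $\mathcal J$ in an arc of length $l/m$. Choose $u_1,\dots,u_m$ whose axes lie in other orbits, and nonstandard powers $v_i$ of $u_i$ with $\|v_i\|=l/m$. Then $J=[o,v_1\cdots v_mo]$ lies in $\mathrm{Fix}(K)$ and consists of $m$ linear pieces.

No translate of $J$ shares length $3l/m$ with one of those members of $\mathcal J$. If $gJ$ shares that length with $J$, then $g$ preserves the axes of two consecutive pieces, so $g\in K$. Let $m\to\infty$ and apply saturation. ∎

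## 5. Similarities

### 5.1 Convex subgroups

For a countable family $\mathcal I$ of arcs, let $\mathrm{Conv}(\mathcal I)$ be the set of $g\in\Gamma_\lambda$ such that $[o,go]$ is a point or a finite union of translates of subarcs of members of $\mathcal I$. It is a subgroup $B\supseteq H$, and $Bo$ is a subtree. We call such subgroups *convex*. An arc $[xo,yo]$ is a *$B$-arc* if $x^{-1}y\in B$.

A *similarity* is an isomorphism $f:B\to B'$ between convex subgroups that fixes $H$ pointwise and induces a bi-Lipschitz homeomorphism $Bo\to B'o$. It is a *homothety of ratio $c$* if it multiplies lengths by $c$.

Fix a similarity $f:B\to B'$ and $c>0$. Each $B$-arc has an image under $f$, defined up to translation. The translates of $Bo$ meet any arc $J$ in disjoint intervals. Let $L(J)$ be the sum of the lengths of the images of these intervals, plus $c$ times the Lebesgue measure of the rest of $J$. The function $L$ is additive and invariant, and $\kappa_0^{-1}|J|\le L(J)\le\kappa_0|J|$ for some constant $\kappa_0$.

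**Theorem 5.1.** *For every finite tuple $z$ in $\Gamma_\lambda$, the similarity $f$ extends to a similarity that is defined on $z$ and sends each arc $J$ to an arc of length $L(J)$.*

For $B=H$ this gives a homothety of ratio $c$. The proof occupies the next three subsections.

**Lemma 5.2.** *If $A,B$ are convex and $A\cap B=H$, then $\langle A,B\rangle$ is convex and equals $A*_HB$. If also $A'\cap B'=H$, then similarities $A\to A'$ and $B\to B'$ have a common extension.*

*Proof.* No $A$-arc overlaps a $B$-arc, so the path traced by an alternating product does not backtrack. ∎

### 5.2 Copies

Let $I$ be a finite disjoint union of arcs. Let $D$ be the disjoint union of $I$ and of countably many arcs in $Bo$ that generate $B$. For $p\in D$ choose $\sigma(p)$ centralizing $Z$ with $\sigma(p)o=p$. An oriented subarc $J=[p,q]$ has the *label* $t(J)=\sigma(p)^{-1}\sigma(q)$.

A *relation* is an equality $h\,t(J)\,k=t(J_1)$ with $h,k\in H$. If $J_1=[p_1,q_1]$, these relations correspond bijectively to the elements $g=\sigma(p_1)h\sigma(p)^{-1}$ that send $p$ to $p_1$ and $q$ to $q_1$.

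A *copy* of $I$ is a map $\sigma':I\to\Gamma_\lambda$ whose values centralize $Z$. We extend it to $D$ by $f\circ\sigma$, and define $t'$, $p'=\sigma'(p)o$ and $J'=[p',q']$ accordingly. The copy is *faithful* if:

- $\|t'(J)\|=L(J)$ for all $J$;
- $t'(J)=f(t(J))$ for all $B$-arcs $J$;
- $t$ and $t'$ satisfy the same relations.

**Lemma 5.3.** *A faithful copy defines an extension of $f$ to $\mathrm{Conv}(D)$, given by $t(J)\mapsto t'(J)$. It sends each arc $J$ to an arc of length $L(J)$.*

*Proof.* A word $h_0t(J_1)h_1\cdots t(J_n)h_n$ traces a concatenation of $n$ arcs. If it backtracks at a junction, cancel the maximal common part there. This cancellation uses a relation, so it is also valid for $t'$. It either removes a letter or removes the backtracking at that junction without affecting the other junctions. We thus reach a word without backtracking.

The corresponding word in $t'$ does not backtrack either, since that would give a relation for $t'$ which fails for $t$. Hence the two words are trivial simultaneously, and the lengths are as stated. ∎

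For $\eta\ge0$, let $n_\eta(J,J_1)$ be the number of cosets $gZ$ that move the endpoints of $J$ to within $\eta$ of the corresponding endpoints of $J_1$.

Assume that all linear subarcs of $I$ are $B$-arcs. If $J\subset I$ is not a $B$-arc, then $n_0(J,J_1)$ is finite. By saturation, $n_{\eta_0}(J,J_1)=n_0(J,J_1)$ for some $0<\eta_0<|J|/10$. Put $\eta=\eta(J,J_1)=\eta_0/3\kappa_0$. Consider these conditions on a copy.

- **(C1)** $t'(J)=f(t(J))$ for each $B$-arc $J\subset I$, and each relation of $t$ between arcs that are not $B$-arcs holds for $t'$.
- **(C2)** $\|t'(J)\|=L(J)$ for each $J\subset I$.
- **(C3)** $n_\eta(J',J_1')\le n_0(J,J_1)$ for each $J\subset I$ that is not a $B$-arc and each $J_1\subset D$.

**Lemma 5.4.** *If every finite set of these conditions can be satisfied, with arbitrarily small errors in (C2), then $I$ has a faithful copy.*

*Proof.* All labels centralize $Z$, so in (C1) one relation for each coset $gZ$ suffices. There are then at most continuum many conditions, and saturation satisfies them simultaneously. For a pair $J,J_1$ of which one is not a $B$-arc, (C1) shows that the relations of $t$ hold for $t'$, and (C3) shows that $t'$ has no others. For two $B$-arcs the relations agree because $f$ is an isomorphism over $H$. ∎

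### 5.3 Minimal arcs

An arc is *minimal* if it is covered by finitely many translates of each of its subarcs. Linear arcs are minimal. A minimal arc either is a $B$-arc or has no subarc that is a $B$-arc.

**Lemma 5.5.** *Let $I$ be linear and $A=\mathrm{Conv}(I)$. There is a homothety $A\to A$ of ratio $c$. If $A\cap B=H$, then $A\cap B'=H$.*

*Proof.* We may assume that $I$ lies in an axis $\ell$ through $o$. Choose $\sigma(p)\in W$, and let $\sigma'(p)$ be $\sigma(p)$ multiplied by $c$ in $W\cong\mathbb R$. All relations have coefficients in $E_0$, so this copy is faithful over $H$.

Write $\ell=\mathrm{Fix}(u)$ with $u\in H$. If $A\cap B'\ne H$, then $\ell\subset B'o$. Applying $f^{-1}$ gives an arc of $Bo$ fixed by $u$, so $A\cap B\neq H$. ∎

**Proposition 5.6.** *Let $I$ be minimal with no linear subarc, and let $\mathcal J$ be a countable family of arcs. There is a homothety of ratio $c$ from $\mathrm{Conv}(I)$ onto some $\mathrm{Conv}(I')$, where $I'$ avoids $\mathcal J$.*

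*Proof.* We use Lemma 5.4 with $B=H$, adding the following conditions to the saturation argument.

- **(C4)** For $\varepsilon>0$ and $J_0\in\mathcal J$, no translate of $I'$ shares length $\varepsilon$ with $J_0$.

We may replace $I$ by any translate of a subarc. So we may assume that $I$ starts at $o$ and that all its subarcs have the same standard stabilizer $K$. Take $\sigma(p)\in C(K)$ and $\sigma(o)=1$.

Let $\mathsf N$ be the normalizer of $K$ in $\mathrm{Conv}(I)$ and $T=\mathrm{Fix}(K)\cap\mathrm{Conv}(I)o$. Every arc of $T$ has stabilizer $K$. Hence $\mathsf N/K$ acts on $T$ with trivial arc stabilizers, and every $g\in\Gamma_\lambda$ that makes $T$ overlap itself lies in $\mathsf N$. Since $n_{\eta_0}(J,J)=n_0(J,J)$, no subgroup acts on a line with dense orbits.

Call $S$, with $K\le S\le\mathsf N$, a *surface subgroup* if $S/K$ acts on its minimal subtree $T_S$ with surface type.

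**Case 1: there is no surface subgroup.** Fix finitely many conditions. Let $P\le H\cap\mathsf N$ properly contain $K$, contain the coefficients of the chosen relations, and be finitely generated modulo $K$. Let $G_1$ be generated by $P$ and the finitely many $\sigma(p)$ involved, including those at the endpoints of $I$.

By Fact 4.2, the freely indecomposable factors in the Grushko decomposition of $G_1/K$ relative to $P/K$ are elliptic. Fact 4.3 gives simplicial trees $T_n$ with equivariant $1$-Lipschitz maps to $T$. The vertex $o_n$ fixed by $P$ maps to $o$. For $a\in P\setminus K$ we have $2d(o,go)=\mathrm{tl}(a\,gag^{-1})$ whenever $go\ne o$, and similarly in $T_n$. Therefore $d(o_n,go_n)\to d(o,go)$.

We realize $T_n$ in $Y$. For each vertex $v$ choose $\tau(v)\in C(K)$ sending $o$ to the image of $v$, with $\tau(o_n)=1$. Put $h(g,v)=\tau(gv)^{-1}g\tau(v)\in H$. For one edge $e=[v,w]$ in each orbit choose $y(e)\in C(K)$ such that $[o,y(e)o]$ is generic of length $c|e|$ with stabilizer $K$. Make these arcs avoid $\mathcal J$ and each other. Put
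$$y(ge)=h(g,v)\,y(e)\,h(g,w)^{-1},$$
which is well defined because $y(e)$ centralizes $K$.

Let $\tau'(v)$ be the product of the $y(e)$ along $[o_n,v]$. There is a unique homomorphism $\rho:G_1\to\Gamma_\lambda$ with $\rho(g)\tau'(v)=\tau'(gv)h(g,v)$. It is the identity on $P$ and restricts to a conjugation on each vertex group. The map $v\mapsto\tau'(v)o$ extends to an equivariant map $T_n\to Y$.

By genericity, if $g\in\Gamma_\lambda$ makes the image of an edge $e$ overlap the image of an edge $e_1$, then $e_1=se$ and $g\in\rho(s)K$ for some $s\in G_1$. Taking $g=1$ shows that no two edges fold at a vertex. So the map is a homothety onto its image, and every element that makes the image overlap itself lies in $\rho(G_1)$.

Put $\sigma'(p)=\rho(\sigma(p))$. The chosen conditions (C1) and (C4) hold, and (C2) holds up to a small error for large $n$. An element counted by $n_\eta(J',J_1')$ has the form $\rho(s)$. The Lipschitz map $T_n\to T$ shows that $s$ is counted by $n_{\eta_0}(J,J_1)$. This gives (C3).

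**Case 2: there is a surface subgroup.** Euler characteristics of hyperbolic conical orbifolds are at most $-1/42$. So we may choose a surface subgroup $S$ that is not of finite index in a larger one.

*Claim 1. If $gT_S$ overlaps $T_S$, then $g\in S$.*

Work modulo $K$. First, $S$ and $g^{-1}Sg$ do not generate their free product. Take an arc $J\subset T_S\cap g^{-1}T_S$. By indecomposability, each of the two groups has a finite subset such that every point of $J$ is sent into $J$ by at least two nontrivial members of it. Start at a point of $J$ with trivial stabilizer in $\langle S,g\rangle$ and use the two subsets alternately. In a free product we would reach $2^n$ distinct points in $n$ steps. But these points lie in a ball of radius $n$ in an orbit of a finitely generated group of isometries of $\mathbb R$, and such groups have polynomial growth.

It follows that $\hat S=\langle S,g\rangle$ has no free splitting relative to the point stabilizers of $S$. Indeed, in such a splitting $S$ and $g^{-1}Sg$ would fix distinct vertices. Apply Fact 4.2 to $\hat S$. By indecomposability, $T_S$ lies in one of the resulting subtrees, which is then invariant under $S$ and $g$. So $\hat S$ is a surface subgroup. Since $S$ is freely indecomposable relative to its point stabilizers, it has finite index in $\hat S$. Hence $\hat S=S$, proving the claim.

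*Claim 2. A finite index subgroup of the mapping class group is induced by automorphisms of $S$ that fix $K$ pointwise and agree on each point stabilizer with conjugation by an element of $C=C_S(K)$.*

Let $Z'$ be the kernel of the map $z\mapsto\prod_{k\in K/Z}kzk^{-1}$ on $Z$. It is normal in $S$ and meets $C$ trivially. By (A1) and the argument of Lemma 4.7(3), $Z'C$ has finite index in $S$.

Remove from the orbifold small discs around the cone points and around one further point. Let $\pi$ be the fundamental groupoid of the resulting surface, with a base point on each boundary component. It is free, so the natural map $\pi\to S/K$ lifts to $s:\pi\to S$. Among the mapping classes $\varphi$ that fix the boundary pointwise, those preserving the composite $\pi\to S/Z'C$ form a subgroup of finite index.

For such $\varphi$, let $s'(\gamma)$ be the unique element of $Z's(\varphi\gamma)\cap Cs(\gamma)$. Then $s'$ is a homomorphism that agrees with $s$ on the boundary loops and induces the same action on $K$. The relations defining $S$ as a quotient of $K\rtimes\pi_1$ involve only $K$ and conjugates of boundary loops. So $s(\gamma)\mapsto s'(\gamma)$ and the identity of $K$ define the required automorphism. This proves Claim 2.

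We may assume $I\subset T_S$. Take $\alpha_n$ as in Lemma 4.5, lifted by Claim 2. Choose one point $p$ in each $S$-orbit meeting $I$. There is $y\in C(K)$ with $yp=p_n$ such that $\alpha_n$ is conjugation by $y$ on $\mathrm{Stab}_S(p)$. This follows from transitivity of $C(K)$ if the stabilizer is $K$, and from Claim 2 otherwise. Thus
$$\sigma'(sp)=\alpha_n(s)\,y\,s^{-1}\sigma(sp)$$
is well defined.

By Claim 1 all relations come from elements of $S$, so (C1) holds. Lemma 4.5(1) gives (C2) up to a small error. By Claim 1 again, an element counted by $n_\eta(J',J_1')$ has the form $\alpha_n(s)$. By Lemma 4.5(3), $s$ lies modulo $K$ in a finite set independent of $n$. So for large $n$ it is counted by $n_{\eta_0}(J,J_1)$, which gives (C3).

Suppose that (C4) fails for some $\varepsilon,J_0$ and infinitely many $n$. Only finitely many translates of $T_S$ meet $J_0$ in length $\varepsilon$, so we may assume $J_0\subset T_S$. Along a subsequence, there are $g_n\in S$ sending the copy of one fixed subarc $I_1\subset I$ into $J_0$. By indecomposability some hyperbolic $s\in S$ makes $I_1$ overlap itself. The elements $g_n\alpha_n(s)g_n^{-1}$ then make $J_0$ overlap itself in a length bounded below, so they form a finite set modulo $K$. Thus $\mathrm{tl}(\alpha_n(s))$ takes finitely many values and converges to $c\,\mathrm{tl}(s)$. This contradicts Lemma 4.5(2). ∎

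### 5.4 General arcs

**Proposition 5.7.** *If every minimal subarc of $I$ is a $B$-arc, then $I$ has a faithful copy.*

*Proof.* Fix finitely many conditions from (C1). Let $\Phi$ consist of the partial isometries given by the chosen relations, their inverses, and the identity maps of the chosen $B$-arcs. Cut $I$ as in Fact 4.1. Call an edge *old* if it is a $B$-arc and *new* otherwise. Edges of the second kind are minimal, hence old. So $\Phi$ permutes the new edges, and the chosen $B$-arcs overlap no new edge.

On subarcs of old edges put $t'=f\circ t$. In each $\Phi$-orbit of new edges choose an edge $e$. It is not linear; let $K$ be its stabilizer. Choose a generic arc in $\mathrm{Fix}(K)$ with stabilizer $K$ and length $L(e)$ that avoids the $B'$-arcs and the generic arcs already chosen. Map $e$ onto it according to $L$. For $p\in e$ choose $\tau(p)\in C(K)\sigma(p)$ sending $o$ to the image of $p$, and put $t'([p,q])=\tau(p)^{-1}\tau(q)$.

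The relations given by elements of $K$ hold for $t'$. So we can define $t'$ on the other edges of the orbit by imposing the relations given by $\Phi$. Multiplying labels along $I$ defines a copy. The chosen conditions hold, because they hold edge by edge.

We claim that every relation of $t'$ holds for $t$. Suppose first that each of the two arcs lies in one edge or in one generating arc of $B$. By the avoidance conditions there are two possibilities.

- Neither lies in a new edge. Then we apply $f^{-1}$.
- They lie in new edges of the same orbit. Transported to $e$, the relation is given by an element of $K$, by genericity. So it holds for $t$.

In particular the copy does not backtrack at the junctions of edges, so (C2) holds exactly. A general relation can now be cut into finitely many relations of the special form. This proves the claim.

Finally, let $g'$ be counted by $n_\eta(J',J_1')$. It maps $J'$, shortened by $\eta$ at each end, onto a subarc of $J_1'$. The corresponding relation holds for $t$. It gives an element $g$ that moves the endpoints of $J$ to within $3\kappa_0\eta=\eta_0$ of those of $J_1$. The coset $gZ$ determines this relation modulo $Z$, and hence determines $g'Z$. So (C3) holds, and Lemma 5.4 applies. ∎

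*Proof of Theorem 5.1.* Let $I$ be the disjoint union of the arcs $[o,z_io]$. Choose a maximal family of pairwise non-overlapping minimal subarcs of $I$. It is countable. Add its members to the domain of $f$ one at a time, using Lemma 5.2 with Lemma 5.5 or Proposition 5.6, and skipping those already in the domain. This does not change $L$. In the union of these extensions, every minimal subarc of $I$ is an arc of the domain. Proposition 5.7 and Lemma 5.3 finish the proof. ∎

**Corollary 5.8.** *Suppose every minimal subarc of the arcs $[o,z_io]$ is a $B$-arc. Let $U$ be an internal set that contains $f(z)$ for every homothety $f$ of ratio $1$ that is defined on $z$ and fixes $B$. Then $U$ contains a tuple from $\mathrm{Conv}(\mathcal I\cup\mathcal J)$, where $\mathcal I$ is a finite set of $B$-arcs inside the $[o,z_io]$, and $\mathcal J$ is a finite set of generic arcs that avoid the $B$-arcs and each other.*

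*Proof.* Start from the identity of $B$ and take $c=1$. Every solution of (C1)–(C3) sends $z$ into $U$. By saturation, so does every solution of some finite set of these conditions. Take the solution constructed in Proposition 5.7. ∎

### 5.5 Elementary substructures

**Proposition 5.9.** *The substructures $\Gamma_\lambda$, $H$ and $\Gamma_{\rm fin}$ are elementary in ${}^*\mathcal M$, and similarities are elementary maps.*

*Proof.* Theorem 5.1 applies to similarities and to their inverses. So they form a back-and-forth system and preserve all formulas evaluated in $\Gamma_\lambda$.

We show by induction on formulas, for all $\lambda$ at once, that truth in $\Gamma_\lambda$ and in $\Gamma$ agree. Let $y$ be a shortest solution in $\Gamma$ of $\psi(x,y)$, where the claim is known for $\psi$. Suppose that $|y|/(|x|+1)$ is infinite, and work at the scale $|y|$. A homothety of ratio $1/2$ fixes $x$ and sends $y$ to a shorter solution, which is impossible. So $|y|=O(|x|+1)$. This completes the induction. The same bound gives the Tarski–Vaught condition for $H$ and $\Gamma_{\rm fin}$. ∎

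**Proposition 5.10.** *Let $B_1,B_2$ be convex and suppose that $B=B_1\cap B_2$ is convex. Every set definable over $B_2$ that meets $B_1$ also meets $B$. In particular, convex subgroups are elementary.*

*Proof.* Let $z\in B_1$ lie in the definable set $U$. Take a maximal family of non-overlapping minimal subarcs of the arcs of $z$, and let $A_0$ be generated by those members that are not $B_2$-arcs. Apply Corollary 5.8 over $\langle B_2,A_0\rangle$.

A subarc of an arc of $z$ that is a $B_2$-arc is a $B$-arc. So we obtain $w(b,y)\in U$, where $w$ is a tuple of words, $b\in B$, and $y$ lies in a convex subgroup $A$ with $A\cap B_2=H$.

Extend the identity of $B_2$ to $y$ by Theorem 5.1, with any ratio $c$. This gives $y_c$ with $\|y_c\|=c\|y\|$ and $w(b,y_c)\in U$. Hence a shortest $y'$ with $w(b,y')\in U$ lies in $H$.

For the last assertion take $B_2=B$ and let $B_1$ contain $B$ and a witness. ∎

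## 6. Main Proof

### 6.1 Symmetric elements

Let $B$ be convex, let $J$ be minimal or generic, and suppose that $A=\mathrm{Conv}(J)$ meets $B$ in $H$. We place $\langle B,A\rangle$ in a convex subgroup $M$ with a large group $\mathcal A$ of automorphisms over $B$.

*Abelian case: $J$ has a linear subarc.* Then $A=H*_{E_0}E$ in the notation of Lemma 4.7(2), because distinct axes do not overlap. Put $M=\langle B,A\rangle=B*_{E_0}E$. Every $\mathbb Q$-linear automorphism of $W$ extends to $M$ over $B$. Write $W=W_0\oplus V$ with both summands of infinite dimension. With $E_1=W_0\rtimes E_0$ and $M_0=B*_{E_0}E_1$, we have $M=M_0*_{E_1}E$. Put $\mathcal A=GL(V)$.

*Free case: $J$ has no linear subarc.* Choose copies $A=A_1,A_2,\dots$ of $A$ under homotheties of ratio $1$, each meeting in $H$ the subgroup generated by $B$ and the earlier copies. For minimal $J$ use Proposition 5.6. For generic $J$ use Lemma 4.8, with labels chosen as in Proposition 5.7. Let $M$ be generated by $B$ and all the $A_i$. It is a star of groups with central group $H$. Let $\mathcal A$ be the symmetric group permuting the $A_i$.

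In both cases $M$ is elementary by Proposition 5.10. Let $T$ be the Bass–Serre tree, with base vertex $v_0$ fixed by $M_0$ or by $H$. In this subsection, lengths in $M$ refer to the union of the vertex groups as generating set.

**Lemma 6.1.** *$M$ is an admissible structure.*

*Proof.* The Cayley graph is quasi-isometric to $T$. Work modulo $Z$. By Lemma 4.7, long paths have stabilizers of bounded order. In the abelian case they lie in a conjugate of some $E\cap gEg^{-1}$ with $g\notin E$. In the free case they lie in a conjugate of some $H\cap aHa^{-1}$ with $a\in A_i\setminus H$, which is the stabilizer of a non-linear arc. This gives (A2).

A subgroup as in (A3) fixes a long path near $v_0$. So an element of bounded length conjugates it into $E_1$, or into such a group $H\cap aHa^{-1}$. Finite subgroups of $E_1$ are conjugate into $E_0$, since $W_0$ is uniquely divisible. By Lemma 4.7(2) and (3), one further generator conjugates the subgroup into a fixed finite set. ∎

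Let $X$ be a set interpretable in $M$ with parameters in $B$.

**Lemma 6.2.** *There is $\varepsilon>0$ with the following property. If $w,w'$ are shortest representatives of the same element of $X$ and $|w|\ge1/\varepsilon$, then some translate of some path $[v_0,w'_jv_0]$ shares at least $\varepsilon|w|$ edges with some path $[v_0,w_iv_0]$.*

*Proof.* Otherwise, regard $M$ as a standard structure and pass to a nonstandard extension of it. We obtain such $w,w'$ of infinite length $\lambda'$ for which all overlaps have length $o(\lambda')$. At the scale $\lambda'$, the arcs of $w$ avoid those of $w'$. By Theorem 5.1, the identity of the convex subgroup generated by the arcs of $w'$ extends to a similarity that halves the length of $w$. The image of $w$ is still equivalent to $w'$, a contradiction. ∎

A *support* of $s\in X$ is a finite-dimensional subspace of $V$, or in the free case a finite set of indices, whose pointwise stabilizer in $\mathcal A$ fixes $s$.

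The intersection $V_0$ of two supports $V_1,V_2$ is a support. To see this, let $\varphi$ fix $V_0$. An automorphism fixing $V_1$ moves $V_2$ to a support $V_2'$ that is independent over $V_0$ from the span of $V_1$ and $\varphi V_1$. Some automorphism fixing $V_2'$ agrees with $\varphi$ on $V_1$, and so $\varphi s=s$. Thus each $s$ has a least support. The same argument applies to $GL(W)$.

Let $Q=\mathrm{Alt}(q)$ act through $\mathcal A$, as a sum of copies of its standard $(q-1)$-dimensional representation on $V$, or with all orbits of size $q$ on the indices.

**Lemma 6.3.** *If $q$ is large enough, depending only on $X$, then every element $s\in X$ fixed by $Q$ is fixed by $\mathcal A$.*

*Proof.* We label the interior vertices of reduced paths in $T$. In the abelian case, a vertex $gE$ entered and left by the edges $gvE_1$ and $gv'E_1$, with $v,v'\in V$, gets the label $\pm(v-v')$. In the free case, a vertex of type $A_i$ gets the label $i$. Other vertices get a blank. One of any four consecutive vertices is not blank. Labels are invariant under $M$ and equivariant under $\mathcal A$, and $Q$ fixes no label other than the blank.

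Let $w$ be a shortest representative of $s$, with length $l$ and paths $\pi_i=[v_0,w_iv_0]$. We show that $l$ is bounded independently of $q$. Suppose $l$ is large, and cut the $\pi_i$ into blocks of length $\lfloor\varepsilon l/3\rfloor$. By Lemma 6.2, for each $\rho\in Q$ there is $g_\rho\in M$ such that $g_\rho\rho$ maps some block into some $\pi_i$. Record the block, the index $i$, the orientation, and the position of the image to within $\varepsilon l/100$. The number of possible records is at most a constant $m$ independent of $q$ and $w$.

Let $R_0\subset Q$ be a set of density at least $1/m$ with a common record. Fix $\rho_0\in R_0$, and let $\beta\subset\pi_i$ be the image of the block under $g_{\rho_0}\rho_0$. Write $a_j$ for the $j$-th label of $\pi_i$. Each $\rho\in R=R_0\rho_0^{-1}$ then satisfies
$$\rho a_j=a_{j+d(\rho)}\quad\text{for all } j \text{ interior to }\beta,\qquad |d(\rho)|\le\varepsilon l/100.$$

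By Gowers's theorem [NP11, Corollary 1], a subset of density at least $1/m$ in $\mathrm{Alt}(q)$ has cube equal to the whole group once $q-1>m^3$ and $q\ge6$. So every element of $Q$ acts on the labels near the middle of $\beta$ by a shift of at most $3\varepsilon l/100$. Shifts commute, so a nonblank label next to the middle of $\beta$ is fixed by all commutators. It is therefore fixed by $Q$, a contradiction.

Thus $l$ is bounded, and so is the dimension or size of the least support of $s$. This support is $Q$-invariant. For large $q$ it must be trivial. ∎

### 6.2 Bounding the elements

**Proposition 6.4.** *With $A$ and $B$ as above, every field $\mathbb K$ interpretable over $B$ satisfies $\mathbb K(\langle B,A\rangle)=\mathbb K(B)$.*

*Proof.* Let $x\in\mathbb K(\langle B,A\rangle)$ be nonzero, and take $q$ large.

In the free case, let $x_i$ be the copy of $x$ in $\langle B,A_i\rangle$. The sum $x_1+\dots+x_q$ is fixed by $Q$, hence by $\mathcal A$. Transposing $1$ and $q+1$ gives $x_1=x_{q+1}$. So $x$ has representatives in both $\langle B,A_1\rangle$ and $\langle B,A_{q+1}\rangle$. By Proposition 5.10 it has one in $B$.

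In the abelian case, let $U\le W$ be a support of $x$ for $GL(W)$. For an injective linear map $v:U\to W$, let $x(v)$ be the image of $x$ under any automorphism extending $v$. Choose an injective $e_0:U\to W_0$. Choose $e_1,\dots,e_q:U\to V$ with $\sum e_i=0$ and with no other linear relations among their values. Let $Q$ permute the $e_i$, and put $v_i=e_0+e_i$. The images of the $v_i$ are independent.

Both $\sum x(v_i)$ and $\prod x(v_i)$ are fixed by $Q$, hence by $GL(V)$. Take an injective $e:U\to V$ whose image is independent from those of all the $e_i$. Some element of $GL(V)$ replaces $e_1,e_2$ by $e_1+e,\ e_2-e$ and fixes the other $e_i$. Therefore
$$x(v_1)+x(v_2)=x(v_1+e)+x(v_2-e),\qquad x(v_1)\,x(v_2)=x(v_1+e)\,x(v_2-e).$$

In a field, the sum and product determine an unordered pair. So $x(v_1+e)$ equals $x(v_1)$ or $x(v_2)$. In either case this element has two supports with zero intersection. Hence $x$ is fixed by $GL(W)$.

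Write a representative of $x$ as $w(b,y)$, with $b\in B$ and $y$ a tuple from $W$. Multiplying $y$ by any real $c>0$ gives another representative. So a shortest $y'$ for which $w(b,y')$ represents $x$ lies in $H$. ∎

**Proposition 6.5.** *Let $\mathbb K$ be a field interpretable in ${}^*\mathcal M$ with parameter $a$. There is a standard $C$ such that every element of $\mathbb K$ has a representative of length at most $C(|a|+1)$.*

*Proof.* Otherwise, by saturation, some element has a shortest representative $z$ with $\lambda=|z|$ infinitely larger than $|a|+1$. Work at this scale, so that $a\in H$.

Let $U$ be the internal set of representatives of those elements of $\mathbb K$ that have no representative of length at most $\lambda/2$. It contains the image of $z$ under any homothety of ratio $1$. Indeed, the inverse homothety extends to any shorter representative.

Apply Corollary 5.8 over the convex subgroup generated by the minimal subarcs of the arcs of $z$. We find a tuple of $U$ in a convex subgroup generated by finitely many minimal or generic arcs. Adding these arcs to $H$ one at a time, Proposition 6.4 shows that the element it represents lies in $\mathbb K(H)$. This contradicts the definition of $U$. ∎

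### 6.3 Bounding the parameters

*Proof of Theorem 3.* Write $\mathbb K=\mathbb K_a$. Consider all parameters for which the same formulas interpret a field internally isomorphic to $\mathbb K$. They form an internal set, so we may assume that $a$ is a shortest one. By Proposition 6.5 it suffices to show that $|a|$ is finite.

Suppose that $\lambda=|a|$ is infinite. Choose, internally, representatives $z(x)$ of length at most $C\lambda$ for $x\in\mathbb K$. The abelian group $(\mathbb K,+)$ has an invariant mean. By saturation, its restriction to internal sets extends to a countably additive invariant probability measure $\nu$. Finite sets are null.

*Step 1. There is a convex $B\ni a$ with $\mathbb K=\mathbb K(B)$.*

Fix a coordinate of $z(x)$, a rational distance from $o$ along its arc, and a direction. For convex $B$, let $\rho_B(x)$ be the supremum of the lengths of the $B$-subarcs that start at this point in this direction, or $0$ if there are none. Let $\chi_B(x)\in\{0,1\}$ record whether the supremum is attained.

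These functions are measurable. Indeed, consider subarcs made of at most $k$ pieces from the first $k$ generating arcs of $B$. By saturation their lengths have a maximum $\rho_k(x)$, and the sets $\{\rho_k\ge s\}$ are countable intersections of internal sets. We have $\rho_B=\sup_k\rho_k$, and $\chi_B=1$ exactly when some $\rho_k$ equals $\rho_B$.

There are countably many such functions, and countably many convex subgroups always lie in a common one. So we can choose $B\ni a$ maximizing all the integrals $\int\rho_B\,d\nu$. We can then enlarge $B$ to maximize all the integrals $\int\chi_B\,d\nu$ as well. For any convex $B_1\supseteq B$, almost every $x$ is now *good*: each subarc of an arc of $z(x)$ that is a $B_1$-arc is a $B$-arc.

Given $x_1\in\mathbb K$, let $B_1$ be generated by $B$ and the arcs of $z(x_1)$. By invariance of $\nu$, there is $x_2$ such that $x_2$ and $x_1+x_2$ are both good. Let $B_2$ be generated by $B$ and the arcs of $z(x_2)$ and $z(x_1+x_2)$. Then $B_1\cap B_2=B$. The set of representatives of $x_1$ is definable over $B_2$ and meets $B_1$. By Proposition 5.10 it meets $B$.

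*Step 2. There are a definable partial function $F$, a tuple $b\in B$ and $\mu=o(\lambda)$ such that $\mathbb K=\{F(a,b,g):|g|\le\mu\}$.*

Every tuple in $B$ is a tuple of words in elements of $H$ and lifts $\sigma(p_1),\dots,\sigma(p_m)$ of points on the generating arcs. There are countably many choices of words and arcs. For each choice, $(p_1,\dots,p_m)$ ranges over a compact cube. By saturation, the elements of $\mathbb K$ obtained from a closed subset of the cube form a countable intersection of internal sets.

Some choice yields a set of positive measure. By repeated bisection, some point of its cube has the property that each of its closed neighbourhoods yields a set of positive measure. Let $b$ be the tuple of lifts at this point. We obtain a fixed tuple of words $w$ such that, for every $\varepsilon>0$, the set
$$X_\varepsilon=\{x\in\mathbb K: x\text{ has a representative }w(b,g)\text{ with }|g|\le\varepsilon\lambda\}$$
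has positive measure.

For any $y\in\mathbb K$, the infinitely many translates $X_\varepsilon+yt$, with $t\in X_\varepsilon$, cannot be pairwise disjoint. Hence $y=(s-s')/(t'-t)$ with $s,s',t,t'\in X_\varepsilon$. This expression defines $F$, independently of $\varepsilon$. Let $\mu$ be the least internal integer such that every $y$ equals $F(a,b,g)$ for some $g$ with $|g|\le\mu$. Then $\mu\le\varepsilon\lambda$ for every $\varepsilon$, as required.

*Step 3.* Let $\theta$ be a homothety of ratio $1/2$ defined on $a$ and $b$. It is elementary and fixes every $g$ with $|g|\le\mu$. So
$$F(a,b,g)\longmapsto F(\theta a,\theta b,g)\qquad(|g|\le\mu)$$
is an *internal* embedding of $\mathbb K_a$ in the field $\mathbb K_{\theta a}$. It is onto: by Proposition 6.5 each element of $\mathbb K_{\theta a}$ has a representative in $\Gamma_\lambda$, and $\theta^{-1}$ extends to that representative. Since $\theta a$ is shorter than $a$, this contradicts the choice of $a$. ∎

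**Corollary 6.6.** *Let $\mathcal M$ consist of an admissible group $G$, a structure $\mathcal N$, and maps $\iota_j$ with bounded images from definable sets of $\mathcal N$ to $G$. Suppose that:*

- *(a) each ball of $G$ lies in a finite union of finite products of elements of $G$ and images of the $\iota_j$;*
- *(b) for each automorphism $\alpha$ of ${}^*\mathcal N$ over $\mathcal N$, some automorphism of $\Gamma_{\rm fin}$ fixes $G$ and sends each $\iota_j(x)$ to $\iota_j(\alpha x)$.*

*Then every infinite field interpretable in ${}^*\mathcal M$ is interpretable in ${}^*\mathcal N$, and every infinite field interpretable in $\mathcal M$ is interpretable in $\mathcal N$.*

*Proof.* By Theorem 3 and (a), the field is a quotient of a finite disjoint union of definable sets of ${}^*\mathcal N$, and its parameters are words in elements of $G$ and values of the $\iota_j$. Treat the arguments of these values as variables. The interpretation then pulls back to finitely many relations on ${}^*\mathcal N$ that are definable in ${}^*\mathcal M$ with standard parameters.

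By (b) and the elementarity of $\Gamma_{\rm fin}$, these relations are invariant under all automorphisms of ${}^*\mathcal N$ over $\mathcal N$. By homogeneity and saturation they are definable in ${}^*\mathcal N$ over $\mathcal N$.

If the original parameters are standard, use Proposition 6.5 in place of Theorem 3. The resulting interpretation then has standard parameters and descends to $\mathcal N$. ∎

### 6.4 Relatively hyperbolic case

*Proof of Theorem 2.* We use the definition in [Os06]. Thus $G$ is the quotient of $\Pi=F(S_0)*P_1*\dots*P_m$, with $S_0$ finite, by finitely many relators, and the relative Dehn function is linear. Take $Z=1$ and the generating set $S_0\cup\bigcup P_i$. Condition (A2) holds by [Os16, Proposition 5.2].

For (A3) we use the coned-off Cayley graph, which is quasi-isometric to our Cayley graph. It has finitely many orbits of edges and finite edge stabilizers. It is also *fine*: each edge lies on finitely many circuits of any given length [Bo12], [Os06, Lemma 2.27].

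Let $F$ and $x$ be as in (A3). Then $F$ moves every point of a geodesic from $1$ to $x$ by at most some $r'=r'(r)$. Let $\gamma$ be the initial segment of length $10r'$. Join the $F$-translates of its first endpoint by an invariant family of paths of length at most $r'$, obtaining a connected graph $\Delta_0$. Define $\Delta_1$ similarly for its last endpoint. The graphs $\Delta_0,\Delta_1$ are disjoint, and $\Delta_0\cup F\gamma\cup\Delta_1$ has boundedly many edges.

The group $F$ acts on the tree of blocks (maximal 2-connected subgraphs and bridges) and cut vertices of this graph. Each $\Delta_i$ meets a block or a cut vertex fixed by $F$. Since $\Delta_0$ and $\Delta_1$ are disjoint, $F$ preserves some block. Any two edges of a block lie on a circuit of bounded length. Write one of its edges as $ye_0$, with $e_0$ in a fixed finite set and $|y|$ bounded. By fineness, $y^{-1}Fy$ lies in a finite set depending only on $r$. So $G$ is admissible.

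Let $\mathcal N$ be the disjoint union of the $P_i$, with the inclusion maps into $G$. Hypothesis (a) of Corollary 6.6 is clear.

The finite-length part of ${}^*\Pi$ is $F(S_0)*{}^*P_1*\dots*{}^*P_m$. By transfer of the isoperimetric inequality, an element of it that is trivial in $\Gamma$ is a product of a standard number of conjugates of relators. The conjugating elements can be taken of finite length, by Proposition 5.9 applied to the relatively hyperbolic group $\Pi$. So $\Gamma_{\rm fin}$ is the quotient of this free product by the same relators, and (b) follows.

Corollary 6.6 and Lemma 3.2 give the theorem. ∎

### 6.5 Mapping class group case

Let $\Sigma$ have genus $g$, with $n$ marked points and $b$ parametrized boundary components, and put $\xi(\Sigma)=3g-3+n+b$. Elements of $\mathrm{Mod}(\Sigma)$ preserve orientation, fix the boundary pointwise, and may permute the marked points. Let $\widehat{\mathr{}\mathrm{Mod}}(\Sigma)$ be the larger group in which boundary components may be permuted, respecting their parametrizations.

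Assume $\xi(\Sigma)\ge1$ and put $G=\widehat{\mathrm{Mod}}(\Sigma)$. The boundary twists freely generate an abelian normal subgroup $Z$ whose centralizer is $\mathrm{Mod}(\Sigma)$. The quotient $\bar G$ has finite index in the mapping class group of the interior. It acts cocompactly on the curve graph, which is hyperbolic [MM99], and the action is acylindrical [Bo08]. Choose a generating set whose Cayley graph is equivariantly quasi-isometric to the curve graph. Then (A1) and (A2) hold.

**Fact 6.7** (stable barycenters, [DMS]). *For each $k$, the mapping class group with a proper word metric has a coarsely equivariant barycenter map on $k$-tuples that is invariant under permutations. The projection of the barycenter to the curve graph lies uniformly close to the convex hull of the projections of the $k$ points.*

Let $F$ be as in (A3) and let $y$ be the barycenter of its elements. Then $y^{-1}Fy$ lies in a fixed ball of the proper metric, and $|y|$ is bounded in terms of $r$. Multiplying $y$ by one of finitely many coset representatives puts it in $\bar G$. So $G$ is admissible.

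A *piece* of $\Sigma$ is one of the following.

- An essential curve or a boundary curve $U$, regarded as an annulus. We put $\mathrm{Mod}(U)=\mathbb Z$ and $\xi(U)=0$.
- An essential connected subsurface $U$ with $1\le\xi(U)<\xi(\Sigma)$, together with an identification with a fixed model of its topological type.

Each piece gives a homomorphism $\iota_U:\mathrm{Mod}(U)\to G$ with bounded image. A boundary curve of a subsurface counts both as contained in it and as disjoint from it.

List the topological types $\Sigma_1,\Sigma_2,\dots$ with $\xi\ge1$ in order of nondecreasing $\xi$. There are finitely many for each value of $\xi$. Let $\mathcal S_j$ be the structure whose sorts are $(\mathbb Z,+)$ and the groups $\widehat{\mathrm{Mod}}(\Sigma_i)$ for $i\le j$, with all the maps $\iota_U$ into these groups. The domains $\mathrm{Mod}(U)$ are definable, being centralizers of boundary twists.

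**Lemma 6.8.** *The hypotheses of Corollary 6.6 hold for $\mathcal M=\mathcal S_j$, $G=\widehat{\mathrm{Mod}}(\Sigma_j)$ and $\mathcal N=\mathcal S_{j-1}$.*

*Proof.* By cocompactness, each ball is covered by finitely many products of constants and curve stabilizers. A curve stabilizer has a subgroup of finite index that is a product of finitely many images of maps $\iota_U$. This gives (a).

Since $g\,\iota_U(x)g^{-1}=\iota_{gU}(x)$, every element of $\Gamma_{\rm fin}$ is given by a word
$$w=g\,\iota_{U_1}(x_1)\cdots\iota_{U_n}(x_n),\qquad g\in G,\quad x_i\in{}^*\mathrm{Mod}(U_i),$$
with standard pieces $U_i$. For (b) it suffices to show that if $w=1$, then the word with each $x_i$ replaced by $\alpha x_i$ is also trivial. We use three moves, each of which commutes with applying $\alpha$.

1. Exchange adjacent letters with disjoint pieces.
2. Merge adjacent letters if one piece is contained in the other. The two maps differ by a basic map of $\mathcal N$, or by conjugation by a standard element of $\widehat{\mathrm{Mod}}(U)$.
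3. If $x_i$ has finite length, use (a) for $U_i$ to rewrite it with standard elements and pieces of $U_i$. If $U_i$ is a curve, this move applies when $x_i$ is a standard integer. Then move the standard elements to the front.

Moves 2 and 3 decrease the natural sum of the ordinals $\omega^{\xi(U_i)}$, and move 1 preserves it. So we may assume that no sequence of moves decreases it. We show that then $w\ne1$ unless $n=0$, which will finish the proof.

Fix a standard marking $\mu$. Let $h_i$ be the product of $g$ and the first $i$ letters, and put $\mu_i=h_i\mu$ and $V_i=h_{i-1}U_i=h_iU_i$. For an internal piece $V$ that is not a boundary curve of $\Sigma_j$, let $d_V$ be the subsurface projection distance [MM00]. We use its elementary properties.

Both $\mu_{i-1}$ and $\mu_i$ have finite intersection with $\partial V_i$. So each is at finite $d_V$-distance from $\partial V_i$ whenever $\partial V_i$ cuts $V$. A mapping class supported away from $V$ changes projections to $V$ by a bounded amount. Consequently:

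> $(*)$ $d_V(\mu_{i-1},\mu_i)$ is finite if $V$ is not contained in $V_i$, and infinite if $V=V_i$.

The second assertion holds because move 3 does not apply.

We claim that the $V_i$ are pairwise distinct. Otherwise choose $i<k$ with $V_i=V_k=V$ and $k-i$ minimal. Suppose that $\partial V$ cuts some $V_l$ with $i<l<k$, and choose such an $l$ with $\xi(V_l)$ maximal. Any other intermediate piece containing $V_l$ would also be cut by $\partial V$, so there is none. By $(*)$, $d_{V_l}(\mu_i,\mu_{k-1})$ is infinite. But both markings are at finite distance from $\partial V$ in $V_l$, a contradiction.

So each intermediate $V_l$ is disjoint from $V$ or contained in it. By induction on $l$, each intermediate $U_l$ is disjoint from $U_i$ or contained in it, and $U_k=U_i$. Move 1 now brings the $i$-th letter next to the first later letter whose piece is contained in $U_i$, and move 2 merges them. This contradiction proves the claim.

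If some $U_i$ is not a boundary curve of $\Sigma_j$, choose one with $\xi(U_i)$ maximal. No other $V_l$ contains $V_i$. By $(*)$, and because $g$ is standard, $d_{V_i}(\mu,w\mu)$ is infinite. So $w\ne1$.

Otherwise the letters are infinite powers of twists about distinct boundary curves. Their product is not standard, so again $w\ne1$. ∎

*Proof of Theorem 1.* If $\xi(\Sigma)\le0$, then $\mathrm{Mod}(\Sigma)$ is finitely generated and virtually abelian, or it is $SL_2(\mathbb Z)$. In the first case it is interpretable in $(\mathbb Z,+)$, and in the second Theorem 2 applies.

Otherwise $\mathrm{Mod}(\Sigma)$ is definable in some $\mathcal S_j$. An infinite field interpretable in a model of its theory gives one interpretable in ${}^*\mathcal S_j$. By Lemma 6.8 and Corollary 6.6, that field is interpretable in ${}^*\mathcal S_{j-1}$, and by induction in ${}^*\mathcal S_0=({}^*\mathbb Z,+)$. The theory of $(\mathbb Z,+)$ interprets no infinite field, so this is impossible. ∎

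## References

- [Bo08] B. Bowditch, *Tight geodesics in the curve complex*, Invent. Math. 171 (2008).
- [Bo12] B. Bowditch, *Relatively hyperbolic groups*, Internat. J. Algebra Comput. 22 (2012).
- [BS19] A. Byron, R. Sklinos, *Fields definable in the free group*, Trans. Amer. Math. Soc. Ser. B 6 (2019).
- [De26] C. Debruille, *Elementarily bounded groups*, arXiv:2612.32379.
- [DGO] F. Dahmani, V. Guirardel, D. Osin, *Hyperbolically embedded subgroups and rotating families in groups acting on hyperbolic spaces*, Mem. Amer. Math. Soc. 245 (2017).
- [DKN] V. Disarlo, T. Koberda, J. de la Nuez González, *The model theory of the curve graph*, arXiv:2008.10490.
- [DMS] M. Durham, Y. Minsky, A. Sisto, *Stable cubulations, bicombings, and barycenters in mapping class groups*, Geom. Topol. 27 (2023).
- [EGPS] V. Erlandsson, M. Gendulphe, I. Pasquinelli, J. Souto, *Mapping class group orbit closures for non-orientable surfaces*, Geom. Funct. Anal. 33 (2023).
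- [GLP] D. Gaboriau, G. Levitt, F. Paulin, *Pseudogroups of isometries of $\mathbb R$ and Rips' theorem on free actions on $\mathbb R$-trees*, Israel J. Math. 87 (1994).
- [Gu08] V. Guirardel, *Actions of finitely generated groups on $\mathbb R$-trees*, Ann. Inst. Fourier 58 (2008).
- [GL17] V. Guirardel, G. Levitt, *JSJ decompositions of groups*, Astérisque 395 (2017).
- [Ha09] U. Hamenstädt, *Invariant Radon measures on measured lamination space*, Invent. Math. 176 (2009).
- [Ho93] W. Hodges, *Model Theory*, Cambridge University Press, 1993.
- [Ho17] C. Horbez, *The boundary of the outer space of a free product*, Israel J. Math. 221 (2017).
- [Hu16] M. Hull, *Small cancellation in acylindrically hyperbolic groups*, Groups Geom. Dyn. 10 (2016).
- [KM06] O. Kharlampovich, A. Myasnikov, *Elementary theory of free non-abelian groups*, J. Algebra 302 (2006).
- [LM08] E. Lindenstrauss, M. Mirzakhani, *Ergodic theory of the space of measured laminations*, Int. Math. Res. Not. (2008).
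- [MM99] H. Masur, Y. Minsky, *Geometry of the complex of curves I*, Invent. Math. 138 (1999).
- [MM00] H. Masur, Y. Minsky, *Geometry of the complex of curves II*, Geom. Funct. Anal. 10 (2000).
- [NP06] L. Newelski, M. Petrykowski, *Weak generic types and coverings of groups I*, Fund. Math. 191 (2006).
- [NP11] N. Nikolov, L. Pyber, *Product decompositions of quasirandom groups and a Jordan type theorem*, J. Eur. Math. Soc. 13 (2011).
- [Os06] D. Osin, *Relatively hyperbolic groups: intrinsic geometry, algebraic properties, and algorithmic problems*, Mem. Amer. Math. Soc. 179 (2006).
- [Os16] D. Osin, *Acylindrically hyperbolic groups*, Trans. Amer. Math. Soc. 368 (2016).
- [Pi96] A. Pillay, *Geometric Stability Theory*, Oxford University Press, 1996.
- [Pi08] A. Pillay, *Forking in the free group*, J. Inst. Math. Jussieu 7 (2008).
- [PPST] C. Perin, A. Pillay, R. Sklinos, K. Tent, *On groups and fields interpretable in torsion-free hyperbolic groups*, Münster J. Math. 7 (2014).
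- [RS94] E. Rips, Z. Sela, *Structure and rigidity in hyperbolic groups I*, Geom. Funct. Anal. 4 (1994).
- [Se06] Z. Sela, *Diophantine geometry over groups VI: the elementary theory of a free group*, Geom. Funct. Anal. 16 (2006).
- [Se10] Z. Sela, *Diophantine geometry over groups X: the elementary theory of free products of groups*, arXiv:1012.0044.
- [Sk] R. Sklinos, *Fields interpretable in the free group*, arXiv:2012.14468.
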